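\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dl}{\,{\rm d}l}
\newcommand{\dm}{\,{\rm d}\mu}
\newcommand{\np}{\nabla^\perp}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname*{osc}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}
\newcommand{\eop}{\hspace*{\fill}$\Box$\medskip}

\title{\bf Prandtl--Batchelor theorems for steady flows of Navier--Stokes fluids in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Prandtl--Batchelor law for steady plane Navier--Stokes flows without the customary
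hypotheses of smooth convergence and nested streamlines. In a container with sliding walls it holds
for every steady solution, with an exponentially small error.
\end{abstract}

\section{Introduction}

Let $u$: $G\to\R^2$ and $p$: $G\to\R$ be smooth on an open set $G\subset\R^2$ and solve
\begin{equation}\label{ns}
\left.\begin{array}{rcl}
-\nu\Delta u+u\cdot\nabla u+\nabla p&=&0\,,\\
\div u&=&0\quad\mbox{on } G
\end{array}\right\}
\end{equation}
with viscosity $\nu>0$. We assume that $u=\np\psi:=(-\partial_2\psi,\partial_1\psi)$ for a stream
function $\psi$, which is automatic if $G$ is simply connected or has impermeable walls. The
vorticity is $\omega:=\Delta\psi$.

Prandtl \cite{pr} in 1904 and Batchelor \cite{ba} in 1956 asserted that $\omega$ becomes constant in
every region of closed streamlines as $\nu\to0$. Their argument is short. The flux of $\nabla\omega$
through a closed streamline vanishes for each $\nu>0$. If this identity survives in the limit, and
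if the limit has nested regular streamlines, then its vorticity is a function of $\psi$ with zero
derivative.

The difficulty lies in the two hypotheses. The first requires convergence of derivatives of $u$, while
the standard a priori bound in a closed container is only $\int|\nabla u|^2\dx\le c/\nu$.
Rigorous work has taken two directions. Fei, Gao, Lin and Tao \cite{fglt} construct particular
solutions obeying the law, close to a rigid rotation of a disk, and Drivas, Iyer and Nguyen
\cite{din} study how the boundary layer selects the constant. Gui, Xie and Xu \cite{gxx} classify
vanishing viscosity limits which are classical Euler flows, without requiring nested streamlines.
To our knowledge it has remained open whether the law holds for general solutions, about whose
convergence nothing smooth is known. This includes separated flows with several eddies, where the
expected limit contains vortex sheets.

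We answer this question affirmatively. Let $\Omega\subset\R^2$ be a smooth bounded domain, not
necessarily simply connected, and prescribe
\begin{equation}\label{bc}
u=g\quad\mbox{on }\partial\Omega
\end{equation}
with a smooth tangential field $g$ of arbitrary size. Then $\psi$ takes constant values
$t_0,\dots,t_m$ on the components of $\partial\Omega$.

\begin{theorem}\label{t1}
There are constants $c,\kappa>0$, depending only on $\Omega$ and $g$, such that for $0<\nu\le1$,
every smooth solution of \eqref{ns}, \eqref{bc} on $\overline\Omega$, every $h>0$ and every component
$V$ of the set $\{x\in\Omega:\min_j|\psi(x)-t_j|>h\}$ we have
\[
\osc_V\omega\le c\,h^{-5/2}\nu^{-7/4}\exp\big(-\kappa h\nu^{-1/4}\big)\,.
\]
\end{theorem}

Nothing is assumed here about the solution. For a local statement we need a notion of closed
streamlines that makes sense for rough flows. If $\Psi$ is continuous on $G$, we call an open set
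$B\Subset G$ a \emph{band} of $\Psi$ over the interval $(a,b)$ if
\[
a<\Psi<b\ \mbox{ in }B\,,\qquad \Psi\in\{a,b\}\ \mbox{ on }\partial B\,.
\]
Then $B_h:=\{x\in B: a+h<\Psi(x)<b-h\}$ is a band over $(a+h,b-h)$. The values of $\Psi$ need not fill
$(a,b)$, and $B$ may contain centres, saddles and separatrices, or surround obstacles.

\begin{theorem}\label{t2}
Let $u_n=\np\psi_n$ solve \eqref{ns} with viscosities $\nu_n\to0$. Suppose that
$\psi_n\rightharpoonup\psi$ weakly in $W^1_{2,\rm loc}(G)$, that $\psi$ is continuous, and that $B$ is
a band of $\psi$.
\begin{enumerate}
\item The vorticity $\Delta\psi$ is constant on each component of $B$, and $u_n\to\np\psi$ in
$C^\infty_{\rm loc}(B)$.
\item For each compact set $C\subset B$ there is $\kappa>0$ such that, for every $k\ge1$ and all
sufficiently large $n$,
\[
\sup_C|\nabla^k\omega_n|\le\exp\big(-\kappa\nu_n^{-1/2}\big)\,.
\]
\end{enumerate}
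\end{theorem}

Thus only the kinetic energy is assumed to be bounded. No boundary condition enters, so the theorem
also applies to closed eddies behind an obstacle. In a closed container it gives the following.

\begin{cor}\label{c1}
Let $u_n$ be smooth solutions on $\overline\Omega$, tangent to $\partial\Omega$, with $\nu_n\to0$ and
$u_n\rightharpoonup u$ in $L^2(\Omega)$. Suppose that $u=\np\psi\in L^q(\Omega)$ for some $q>2$, and
let $\Sigma$ be the set where $\psi$ equals one of its finitely many boundary values.
\begin{enumerate}
\item The vorticity of $u$ is constant on each component of $\Omega\setminus\Sigma$, and $u=0$
a.e.~on $\Sigma$.
\item If $u\in C^1(\Omega)$, then its vorticity is constant on $\Omega$.
\end{enumerate}
\end{cor}

\begin{remark}
Part 2 is a selection principle of the type studied in \cite{gxx}, now under weak convergence.
Our results concern the eddies only. They do not determine the constants, the size or position of
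$\Sigma$, or the structure of the viscous layers around $\Sigma$.
\end{remark}

Both theorems rest on one inequality, whose constants depend neither on the viscosity nor on the
shape of the streamlines.

\begin{theorem}\label{t3}
Let $u=\np\psi$ solve \eqref{ns}, let $B$ be a band of $\psi$ over $(a,b)$, let $0<6h<b-a$ and put
$T:=B\setminus B_{3h}$. Then for every component $V$ of $B_{3h}$
\[
\osc_V\omega\le\frac{60}{h^3}\,\|u\|_{L^2(T)}\|u\|^3_{L^6(T)}
\exp\Bigg(-\frac{h^{3/2}}{4\,\nu^{1/2}\|u\|_{L^2(T)}}\Bigg)\,.
\]
\end{theorem}

The starting point is an idea of Bildhauer, Fuchs and Zhang \cite[Section 5]{bfz}, who use it to prove
a Liouville theorem. They test the vorticity equation with a power of $\omega$ times a power of a
cut-off function $\eta$, so that convection enters only through $u\cdot\nabla\eta$. They then write
$\omega$ as a divergence, gain a higher power of $\omega$ and absorb the vorticity on the right-hand
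side. We take $\eta$ to be a function of $\psi$, as has been done for passive scalars in given
cellular flows (see \cite{npr}). Then $u\cdot\nabla\eta=0$, and the viscosity drops out of their
estimate. The exponential factor comes from the function $p+\frac12|u|^2-\psi\omega$ introduced by
Amick \cite{am}. The step we believe to be new is Lemma \ref{l2}, in which two such functions,
belonging to different streamlines, are compared.

The method also gives Batchelor's law for axisymmetric flows without swirl. Here
$G\subset\{(r,z):r>0\}$ and $(u^r,u^z)=r^{-1}\np\psi$.

\begin{theorem}\label{t4}
Let $u_n$ be smooth steady axisymmetric Navier--Stokes flows without swirl, with $\nu_n\to0$ and
$\psi_n\rightharpoonup\psi$ in $W^1_{6,\rm loc}(G)$. On each component of a band of $\psi$ the functions
$r^{-1}(\partial_ru_n^z-\partial_zu_n^r)$ converge locally uniformly to a constant.
\end{theorem}

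Our last result shows that the power $\nu^{-1/2}$ in Theorem \ref{t2} cannot be improved.

\begin{theorem}\label{t5}
For small $\nu$ there are solutions $u_\nu$ of \eqref{ns} in the unit disk, tangent to the boundary,
which converge in $W^1_2$ to a rigid rotation and satisfy
\[
\osc_{|x|<1/2}\omega_\nu\ge\exp\big(-5\nu^{-1/2}\big)\,.
\]
\end{theorem}

Section \ref{s2} contains the estimates on bands and the proof of Theorem \ref{t3}. From these we
deduce Theorem \ref{t1} in Section \ref{s3}, and Theorem \ref{t2}, Corollary \ref{c1} and Theorem
\ref{t4} in Section \ref{s4}. The example is constructed in Section \ref{s5}, and two elementary
lemmas are proved in the appendix.

\section{Estimates for the vorticity on bands}\label{s2}

To cover plane and axisymmetric flows together, we consider smooth functions $w$, $\Psi$, $P$,
$\rho>0$ and a smooth field $\xi$ on $G$ such that
\begin{equation}\label{sys}
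\nabla P=\nu\rho\,\np w+w\nabla\Psi\,,\qquad \rho w=\div\xi\,.
\end{equation}
We put ${\rm d}\mu:=\rho\dx$ and $U:=\max\{|\nabla\Psi|,|\xi|/\rho\}$. For a solution of \eqref{ns} we
have $\Delta u=\np\omega$ and $u\cdot\nabla u=\frac12\nabla|u|^2-\omega\nabla\psi$. Hence \eqref{sys}
holds with
\begin{equation}\label{plane}
w=\omega\,,\quad\Psi=\psi\,,\quad P=p+\tfrac12|u|^2\,,\quad\rho=1\,,\quad\xi=\nabla\psi\,,\quad U=|u|\,.
\end{equation}
Taking the curl of the first equation in \eqref{sys} gives
\begin{equation}\label{vort}
\nu\div(\rho\nabla w)=\np\Psi\cdot\nabla w\,.
\end{equation}
In this section $B$ is a band of $\Psi$ over $(a,b)$, and we write
\[
\Gamma_t:=\{x\in B:\Psi(x)=t\}\,,\qquad E(A):=\int_A|\nabla w|^2\dm\,,\qquad K(A):=\int_AU^2\dm\,.
\]
By Sard's theorem almost every $t\in(a,b)$ is a regular value. For such $t$ the compact set $\Gamma_t$
is a finite, possibly empty, union of smooth closed curves.

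The first lemma is the argument of \cite{bfz} with a cut-off along streamlines.

\begin{lemma}\label{l1}
If $0<2h<b-a$, then
\[
E\big(\{x\in B:a+h\le\Psi\le b-h\}\big)\le44^2h^{-4}\int_BU^6\dm\,.
\]
\end{lemma}

\pf{Lemma \ref{l1}} Let $\eta:=\min\{1,(\Psi-a)/h,(b-\Psi)/h\}$ in $B$ and $\eta:=0$ elsewhere. This
is a Lipschitz function with $|\nabla\eta|\le U/h$. Put
\[
X:=\int_B\eta^4|\nabla w|^2\dm\,,\qquad Y:=\int_B\eta^2U^2w^2\dm\,,\qquad Z:=\int_B\eta^3|w|^3\dm\,.
\]
We multiply \eqref{vort} by $\eta^4w$. The right-hand side integrates to zero by Lemma \ref{a1},
part 1. Dividing by $\nu$ we get
\[
X=-4\int_B\eta^3w\,\nabla w\cdot\nabla\eta\dm\le4h^{-1}X^{1/2}Y^{1/2}\,,
\]
so that $X\le16h^{-2}Y$. The second equation in \eqref{sys} and an integration by parts give
\[
Z=-\int_B\xi\cdot\nabla\big(\eta^3|w|w\big)\dx\le2X^{1/2}Y^{1/2}+3h^{-1}Y\le11h^{-1}Y\,.
\]
By H\"older's inequality $Y^3\le Z^2\int_BU^6\dm$. Therefore $Y\le11^2h^{-2}\int_BU^6\dm$, and the
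bound for $X$ yields the claim. \eop

For $t\in\R$ we define Amick's function $\gamma_t:=P-(\Psi-t)w$. From \eqref{sys} we obtain
\begin{equation}\label{gam}
\nabla\gamma_t=\nu\rho\,\np w-(\Psi-t)\nabla w\,.
\end{equation}
Since $\gamma_t=\gamma_s+(t-s)w$, it follows that
\begin{equation}\label{jac}
\np w\cdot\nabla\gamma_s=\nu\rho|\nabla w|^2\,,\qquad
\np\gamma_t\cdot\nabla\gamma_s=(t-s)\,\nu\rho|\nabla w|^2\,.
\end{equation}
We also use the following truncation. If $S\subset\R$ is a finite union of compact intervals of total
length $|S|$ and $\eps>0$, then there is $F\in C^\infty(\R)$ with
\begin{equation}\label{F}
0\le F'\le1\,,\qquad F'=1\ \mbox{ on }S\,,\qquad|F|\le\tfrac12(|S|+\eps)\,.
\end{equation}

\begin{lemma}\label{l2}
If $0<2d<b-a$, then
\[
E(B_d)\le\frac{2\nu}{d^3}\,K(B\setminus B_d)\,E(B\setminus B_d)\,.
\]
\end{lemma}

\pf{Lemma \ref{l2}} Let $k:=d/3$ and
\[
M_1:=\int_{B\setminus B_k}|\nabla\Psi||\nabla w|\dm\,,\qquad
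M_2:=\int_{B_{2k}\setminus B_{3k}}|\nabla\Psi||\nabla w|\dm\,.
\]

\emph{Step 1: two short sets of values.} By the coarea formula there are regular values
$s\in(a,a+k)$ and $t\in(b-k,b)$ with
\[
\int_{\Gamma_s\cup\Gamma_t}\rho|\nabla w|\dl\le M_1/k\,.
\]
For $\tau\in\{s,t\}$ let $S_\tau:=\gamma_\tau(\Gamma_\tau)$. On $\Gamma_\tau$ we have
$|\nabla\gamma_\tau|=\nu\rho|\nabla w|$ by \eqref{gam}. The oscillation of a function on a closed
curve is at most half of its total variation, hence
\begin{equation}\label{short}
|S_s|+|S_t|\le\frac{\nu M_1}{2k}\,.
\end{equation}
Let $F_\tau$ be chosen for $S_\tau$ according to \eqref{F}.

\emph{Step 2: wherever $\nabla w\ne0$, one of these values is taken.} The function
$f_\tau:=\gamma_\tau-F_\tau(\gamma_\tau)$ is constant on each curve of $\Gamma_\tau$. With
$D:=\{x\in B:s<\Psi<t\}$, part 2 of Lemma \ref{a1} and \eqref{jac} give
\[
0=\int_D\np f_t\cdot\nabla f_s\dx
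=(t-s)\,\nu\int_D\big(1-F_t'(\gamma_t)\big)\big(1-F_s'(\gamma_s)\big)|\nabla w|^2\dm\,.
\]
The last integrand is continuous and non-negative, so it vanishes identically. Consequently
\begin{equation}\label{cover}
|\nabla w|^2\le\big(F_s'(\gamma_s)+F_t'(\gamma_t)\big)|\nabla w|^2\quad\mbox{in }D\,.
\end{equation}

\emph{Step 3: a Caccioppoli inequality for $\gamma_\tau$.} Let $\chi$ be the continuous function which
equals $1$ on $[a+3k,b-3k]$, vanishes outside $(a+2k,b-2k)$ and is affine on the two remaining
intervals. Then $|\chi'|\le1/k$. The support of $\chi(\Psi)$ in $B$ lies in $D$, and
$|\Psi-\tau|\ge k$ on it. As $\np w$ is solenoidal, \eqref{jac} shows
\begin{eqnarray}
0&=&\int_B\np w\cdot\nabla\big[\chi(\Psi)F_\tau(\gamma_\tau)\big]\dx\nonumber\\
&=&\nu\int_B\chi(\Psi)F_\tau'(\gamma_\tau)|\nabla w|^2\dm
+\int_B\chi'(\Psi)F_\tau(\gamma_\tau)\,\np w\cdot\nabla\Psi\dx\,.\label{test}
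\end{eqnarray}
Multiplying \eqref{gam} by $\np\Psi$ we find
\[
(\Psi-\tau)\,\np w\cdot\nabla\Psi=\np\Psi\cdot\nabla\gamma_\tau-\nu\rho\,\nabla\Psi\cdot\nabla w\,.
\]
We insert this into the last integral of \eqref{test}. Since $F_\tau(\gamma_\tau)\nabla\gamma_\tau$ is
a gradient, the term containing $\np\Psi\cdot\nabla\gamma_\tau$ integrates to zero by Lemma \ref{a1},
part 1. After division by $\nu$ there remains
\[
\int_B\chi(\Psi)F_\tau'(\gamma_\tau)|\nabla w|^2\dm
=\int_B\frac{\chi'(\Psi)}{\Psi-\tau}\,F_\tau(\gamma_\tau)\,\nabla\Psi\cdot\nabla w\dm
\le\frac{|S_\tau|+\eps}{2k^2}\,M_2\,.
\]
We add these inequalities for $\tau=s$ and $\tau=t$, use \eqref{cover} and \eqref{short}, and let
$\eps\to0$. The result is
\[
E(B_d)\le\frac{\nu M_1M_2}{4k^3}\le\frac{\nu(M_1+M_2)^2}{16k^3}
\le\frac{27\nu}{16d^3}\,K(B\setminus B_d)\,E(B\setminus B_d)\,,
\]
where the last step is the Cauchy--Schwarz inequality. \eop

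The next lemma turns integral bounds into pointwise ones without any Poincar\'e constant.

\begin{lemma}\label{l3}
If $0<2h<b-a$ and if $V$ is a component of $B_h$, then
\[
\osc_Vw\le\frac1{2h}\int_{B\setminus B_h}|\nabla\Psi||\nabla w|\dx\,.
\]
\end{lemma}

\pf{Lemma \ref{l3}} As in Step 1 above, there are regular values $s\in(a,a+h)$ and $t\in(b-h,b)$ for
which the length of $S:=w(\Gamma_s\cup\Gamma_t)$ does not exceed the right-hand side of the claim.
Choose $F$ as in \eqref{F}. Then $f:=w-F(w)$ is constant on each boundary curve of
$D:=\{x\in B:s<\Psi<t\}$. By Lemma \ref{a1} and \eqref{jac}
\[
0=\int_D\np f\cdot\nabla\gamma_s\dx=\nu\int_D\big(1-F'(w)\big)|\nabla w|^2\dm\,.
\]
Hence $\nabla f=0$ in $D\supset V$, and $\osc_Vw=\osc_VF(w)\le|S|+\eps$. \eop

\begin{lemma}\label{l4}
Let $0<6h<b-a$, $T:=B\setminus B_{3h}$ and $R:=h^3/(\nu K(T))$. Then for every component $V$ of
$B_{3h}$
\[
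\osc_Vw\le\frac{60}{h^3\inf_T\rho}\,K(T)^{1/2}\Bigg[\int_TU^6\dm\Bigg]^{1/2}e^{-\sqrt R/4}\,.
\]
\end{lemma}

\pf{Lemma \ref{l4}} Note that $K(T)>0$, since $\Psi$ is not locally constant near $\partial B$.
Lemma \ref{l1}, applied to the two bands $B\cap\{\Psi<a+3h\}$ and $B\cap\{\Psi>b-3h\}$, gives
\begin{equation}\label{start}
E_0:=E(B_h\setminus B_{2h})\le44^2h^{-4}\int_TU^6\dm\,.
\end{equation}
Let $N$ be the integer part of $\sqrt R/(e\sqrt2)$. We claim that
\begin{equation}\label{osc}
\osc_Vw\le\frac{K(T)^{1/2}E_0^{1/2}}{2h\inf_T\rho}\,e^{-N}\,.
\end{equation}
For $N=0$ this follows from Lemma \ref{l3} for the band $B_h$. For $N\ge1$ let $d:=h/N$ and
$K_j:=K(B_{h+jd}\setminus B_{h+(j+1)d})$, so that $K_0+\dots+K_{N-1}\le K(T)$. We apply Lemma \ref{l2}
to the bands $B_{h+jd}$, $j=0,\dots,N-1$, and use the inequality between the geometric and the
arithmetic mean:
\[
E(B_{2h})\le E_0\prod_{j=0}^{N-1}\frac{2\nu K_j}{d^3}
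\le E_0\Big(\frac{2N^2}{R}\Big)^N\le E_0\,e^{-2N}\,.
\]
Now \eqref{osc} follows from Lemma \ref{l3} for the band $B_{2h}$. Since $e\sqrt2<4$, we have
$e^{-N}\le e^{1-\sqrt R/4}$. Since $22e<60$, \eqref{start} and \eqref{osc} prove the lemma. \eop

\pf{Theorem \ref{t3}} This is Lemma \ref{l4} with the choice \eqref{plane}. \eop

\section{The case of a container with sliding walls}\label{s3}

Here $c$ denotes constants depending only on $\Omega$ and $g$. The total energy is not known to stay
bounded as $\nu\to0$, but Theorem \ref{t3} involves only the energy between nearby streamlines.

\pf{Theorem \ref{t1}} By Lemma \ref{a2} and Sobolev's inequality
\begin{equation}\label{apr}
\|\omega\|_{L^1(\Omega)}+\|u\|_{L^6(\Omega)}\le c\,\nu^{-1/2}\,.
\end{equation}
Let $t\notin\{t_0,\dots,t_m\}$ be a regular value of $\psi$. The boundary of $\{\psi>t\}$ consists of
$\{\psi=t\}$ and of some components of $\partial\Omega$. The divergence theorem for $\nabla\psi$ gives
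\begin{equation}\label{circ}
\int_{\{\psi=t\}}|\nabla\psi|\dl\le\int_\Omega|\omega|\dx+\int_{\partial\Omega}|g|\dl\le c\,\nu^{-1/2}\,.
\end{equation}

The interval $\psi(V)$ lies in a component $(\alpha,\beta)$ of $\R\setminus\{t_0,\dots,t_m\}$. If an
endpoint is infinite, we replace it by $\pm(\max|\psi|+2h)$. Then
\[
B:=\{x\in\Omega:\alpha+h/4<\psi(x)<\beta-h/4\}
\]
is a band with $B\Subset\Omega$ and $V\subset B_{3h/4}$. On $T:=B\setminus B_{3h/4}$ the values of
$\psi$ lie in two intervals of length $3h/4$. The coarea formula and \eqref{circ} therefore show
\[
\int_T|u|^2\dx\le c\,h\,\nu^{-1/2}\,.
\]
We insert this bound and \eqref{apr} into Theorem \ref{t3}, with $h/4$ in place of $h$, and obtain the
assertion. \eop

\section{The case of weakly convergent flows}\label{s4}

In this section $c$ is independent of $n$, and we may assume $\nu_n\le1$. Because of the exponential
factor, a crude bound in $L^6$ is sufficient.

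\begin{lemma}\label{l5}
Under the hypotheses of Theorem \ref{t2} we have $\|u_n\|_{L^6(B)}\le c\,\nu_n^{-2}$.
\end{lemma}

\pf{Lemma \ref{l5}} We drop the index $n$. Fix $\zeta\in C_0^\infty(G)$ with $0\le\zeta\le1$ and
$\zeta=1$ near $\overline B$, take all norms over its support, and let $y:=\|\zeta^2\omega\|_2$. The
norms $\|u\|_2$ and $\|\psi\|_6$ are bounded. The curl and the divergence of $\zeta^2u$ are bounded in
$L^2$ by $c(1+y)$, hence
\[
\|\zeta^2u\|_6\le c(1+y)\,,\qquad\|\zeta u\|_3\le\|\zeta^2u\|_6^{1/2}\|u\|_2^{1/2}\le c(1+y)^{1/2}\,.
\]
We test $\nu\Delta\omega=u\cdot\nabla\omega$ with $\zeta^4\psi$. Since $u\cdot\nabla\psi=0$, we get
\[
\nu\int_G\omega\,\Delta(\zeta^4\psi)\dx=-\int_G\omega\psi\,u\cdot\nabla\zeta^4\dx\,.
\]
Thus $\nu y^2\le c\nu y+cy\|\psi\|_6\|\zeta u\|_3\le cy(1+y)^{1/2}$, which gives $y\le c\nu^{-2}$. \eop

\pf{Theorem \ref{t2}} Let $C\subset B$ be a closed disk. We first show that
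\begin{equation}\label{rate}
\limsup_{n\to\infty}\ \nu_n^{1/2}\log\osc_C\omega_n<0\,.
\end{equation}
We may pass to a subsequence along which the upper limit is a limit. Fix $h>0$ such that
$a+7h\le\psi\le b-7h$ on $C$.

The functions $\psi_n$ need not converge uniformly, so we work on a grid. With $\zeta$ as above and
$v_n:=\zeta(\psi_n-\psi)$, Rellich's theorem gives
\[
\int_\R\sup_{x_1}|v_n|^2\,{\rm d}x_2\le2\|v_n\|_{L^2}\|\partial_1v_n\|_{L^2}\to0\,,
\]
and likewise with the variables exchanged. Along a further subsequence $v_n\to0$ uniformly on almost
every horizontal and vertical line. We can therefore choose an arbitrarily fine square grid made of
such lines. We take it so fine that each closed square meeting the compact set
\[
A:=\{x\in B:a+h\le\psi(x)\le b-h\}
\]
lies in $B$, and that $\psi$ oscillates by less than $h$ on it. Let $O$ be the interior of the union
of these squares. Then $A\subset O$, and for large $n$ we have $|\psi_n-\psi|<h$ on the grid lines in
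$\overline O$.

On $\partial O$ we have $\psi<a+h$ or $\psi>b-h$, hence $\psi_n<a+2h$ or $\psi_n>b-2h$. It follows that
\[
B^n:=\{x\in O:a+2h<\psi_n(x)<b-2h\}
\]
is a band of $\psi_n$. Let $L$ be the union of the boundaries of the squares meeting $C$. This is a
connected subset of $A$ on which $a+5h<\psi_n<b-5h$. So $L$ lies in one component of $B^n_{3h}$. The
maximum principle for \eqref{vort} in each square, Theorem \ref{t3}, the energy bound and Lemma
\ref{l5} now give
\[
\osc_C\omega_n\le\osc_L\omega_n\le c\,\nu_n^{-6}\exp\big(-c^{-1}\nu_n^{-1/2}\big)\,,
\]
and \eqref{rate} is proved.

We return to the full sequence. Since $\omega_n\to\Delta\psi$ in the sense of distributions,
\eqref{rate} shows that $\omega_n$ converges uniformly on $C$ to a constant. Hence $\Delta\psi$ is
locally constant in $B$. Moreover $u_n$ is bounded in $C^{0,1/2}_{\rm loc}$ in the interior of $C$,
because $\Delta\psi_n=\omega_n$.

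Suppose that $u_n$ is bounded there in $C^{k,1/2}_{\rm loc}$. Schauder's estimates for
$\nu_n\Delta\omega_n=u_n\cdot\nabla\omega_n$ on disks of radius $\nu_n$ give
\[
\|\nabla\omega_n\|_{C^{k+1}(C')}\le c\,\nu_n^{-k-2}\osc_C\omega_n
\]
for each smaller concentric disk $C'$. By \eqref{rate} the right-hand side is at most
$\exp(-\kappa\nu_n^{-1/2})$ for large $n$, with $\kappa>0$ independent of $k$. In particular $u_n$ is
bounded in $C^{k+1,1/2}_{\rm loc}$. Induction on $k$ and a covering by disks prove both assertions.
\eop

\pf{Corollary \ref{c1}} After normalization the stream functions converge weakly in $W^1_2(\Omega)$.
Their limit $\psi$ is constant on each component of $\partial\Omega$, and it is continuous on
$\overline\Omega$ because $q>2$. If $x_0\in\Omega\setminus\Sigma$, then $\{|\psi-\psi(x_0)|<\delta\}$ is
a band for small $\delta$, and Theorem \ref{t2} applies. The gradient of a Sobolev function vanishes
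a.e.~on each level set, so part 1 follows.

Now let $u\in C^1(\Omega)$ and suppose that $\omega(x_0)\ne0$. Then $\nabla^2\psi(x_0)\ne0$. Hence there
are two independent directions in which the pure second derivatives of $\psi$ do not vanish on a small
parallelogram around $x_0$ with sides in these directions. A segment in the parallelogram parallel to
a side meets $\Sigma$ in finitely many points. By part 1 and continuity, $\omega$ is constant on each
such segment, and therefore on the parallelogram. Thus $\{\omega=\omega(x_0)\}$ is both open and
closed in $\Omega$. \eop

\pf{Theorem \ref{t4}} We drop the index, write $x=(r,z)$ and put
$w:=r^{-1}(\partial_ru^z-\partial_zu^r)$. The meridional components of $\Delta u$ are
$r\np w+2w\nabla z$, and those of $u\cdot\nabla u$ are $\frac12\nabla|u|^2-w\nabla\psi$. Hence
\eqref{sys} holds with
\[
\rho=r\,,\qquad\Psi=\psi+2\nu z\,,\qquad P=p+\tfrac12|u|^2\,,\qquad\xi=r^{-1}\nabla\psi\,.
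\]
The functions $\Psi_n$ converge weakly in $W^1_{6,\rm loc}(G)$ to the continuous function $\psi$. On a
band of $\psi$ the weight $r$ is bounded above and away from zero, and $U_n$ is bounded in $L^6$. The
proof of \eqref{rate} therefore applies to $w_n$ and $\Psi_n$, with Lemma \ref{l4} in place of Theorem
\ref{t3} and Lemma \ref{l5}. As $w_n$ converges in the sense of distributions, the claim follows. \eop

\section{Proof of Theorem \ref{t5}}\label{s5}

We perturb the rotation $u_0(x):=(-x_2,x_1)$. Let $r,\theta$ be polar coordinates, let $I_1$ be the
modified Bessel function, and put $\lambda:=e^{i\pi/4}\nu^{-1/2}$ and
\[
v:=\np\operatorname{Re}\Big(\lambda^{-2}\big[I_1(\lambda r)-rI_1(\lambda)\big]e^{i\theta}\Big)\,.
\]
This field is smooth and tangent to the unit circle. Its vorticity
$w=\operatorname{Re}\big(I_1(\lambda r)e^{i\theta}\big)$ solves $\nu\Delta w=u_0\cdot\nabla w$. Since $u_0$
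has constant vorticity, $-\nu\Delta v+u_0\cdot\nabla v+v\cdot\nabla u_0$ is a gradient. The formula
\[
I_1(\lambda r)e^{i\theta}=\frac1{2\pi}\int_0^{2\pi}
e^{\lambda(x_1\cos\alpha+x_2\sin\alpha)}e^{i\alpha}\,{\rm d}\alpha
\]
shows that $\|v\|_{C^1}\le e^{2/\sqrt\nu}$ on the unit disk for small $\nu$. On $D:=\{|x|<1/2\}$ the
function $w$ has mean zero. Moreover $\|w\|_{L^2(D)}\to\infty$ as $\nu\to0$, because $|I_1|$ grows
exponentially along the ray of argument $\pi/4$.

Let $\eps:=e^{-5/\sqrt\nu}$. For smooth tangential boundary data and any $\nu>0$, problem \eqref{ns},
\eqref{bc} has a smooth solution (Leray's theorem, see \cite[Chapter IX]{ga}). Let $u_\nu$ be one with
the boundary values of $u_0+\eps v$, and put $z:=u_\nu-u_0-\eps v$. We test the equation for $z$ with
$z$. As $\nabla u_0$ is antisymmetric,
\begin{eqnarray*}
\nu\|\nabla z\|_2^2&=&-\eps\int(z\cdot\nabla v)\cdot z\dx-\eps^2\int(v\cdot\nabla v)\cdot z\dx\\
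&\le&c\,e^{-3/\sqrt\nu}\|\nabla z\|_2^2+c\,\eps\,e^{-1/\sqrt\nu}\|\nabla z\|_2\,.
\end{eqnarray*}
Hence $\|\nabla z\|_2=o(\eps)$, and $u_\nu\to u_0$ in $W^1_2$. From
$\omega_\nu=2+\eps w+\operatorname{curl}z$ we obtain for small $\nu$
\[
\inf_{\sigma\in\R}\|\omega_\nu-\sigma\|_{L^2(D)}\ge\eps\|w\|_{L^2(D)}-o(\eps)\ge\eps\,.
\]
Since $D$ has area less than $1$, this gives $\osc_D\omega_\nu\ge\eps$. \eop

\appendix
\section*{Appendix. Auxiliary results}
\setcounter{section}{1}\setcounter{lemma}{0}

\begin{lemma}\label{a1}
Let $B$ be a band over $(a,b)$ of a function $\Psi\in C^\infty(G)$.
\begin{enumerate}
\item For every bounded Borel function $m$ and every $f\in C^1(G)$
\[
\int_Bm(\Psi)\,\np\Psi\cdot\nabla f\dx=0\,.
\]
\item Let $s<t$ be regular values in $(a,b)$ and $D:=\{x\in B:s<\Psi<t\}$. If $f_1,f_2\in C^\infty(G)$,
and if on each curve of $\partial D$ at least one of them is constant, then
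\[
\int_D\np f_1\cdot\nabla f_2\dx=0\,.
\]
\end{enumerate}
\end{lemma}

\pf{Lemma \ref{a1}} By the coarea formula the first integral equals
$\int_a^bm(t)\int_{\Gamma_t}\partial_lf\dl\,{\rm d}t$, where $\partial_l$ is the derivative along the
unit tangent $\np\Psi/|\nabla\Psi|$. For almost every $t$ the inner integral is taken over closed
curves and vanishes. By Stokes' theorem the second integral equals $\int_{\partial D}f_1\,{\rm d}f_2$,
and each closed boundary curve contributes zero. \eop

The following bound is the steady case of a well known estimate for boundary driven flows, see
\cite{dc} and \cite{wa}. We include the short argument.

\begin{lemma}\label{a2}
Every smooth solution of \eqref{ns}, \eqref{bc} with $0<\nu\le1$ satisfies
$\|u\|_{W^1_2(\Omega)}\le c(\Omega,g)\,\nu^{-1/2}$.
\end{lemma}

\pf{Lemma \ref{a2}} Let $d$ be the distance to $\partial\Omega$. Choose
$\tilde g\in C^\infty(\overline\Omega)$ with $g=\tilde g\,\np d$ on $\partial\Omega$, and
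$\vartheta\in C_0^\infty([0,1))$ with $\vartheta(0)=0$ and $\vartheta'(0)=1$. For small $\delta$ the field
$A:=\np[\delta\,\vartheta(d/\delta)\,\tilde g]$ equals $g$ on $\partial\Omega$, vanishes for $d\ge\delta$,
and satisfies $|A|+\delta|\nabla A|\le c$. We test \eqref{ns} with $v:=u-A$ and use
$\|v\|_{L^2(\{d<\delta\})}\le c\delta\|\nabla v\|_2$:
\begin{eqnarray*}
\nu\|\nabla v\|_2^2&=&-\nu\int_\Omega\nabla A:\nabla v\dx+\int_\Omega(u\cdot\nabla v)\cdot A\dx\\
&\le&c\,\|\nabla v\|_2\big(\nu\delta^{-1/2}+\delta^{1/2}+\delta\|\nabla v\|_2\big)\,.
\end{eqnarray*}
If $\delta$ is a sufficiently small fixed multiple of $\nu$, the last term can be absorbed. Then both
$v$ and $A$ are bounded in $W^1_2(\Omega)$ by $c\,\nu^{-1/2}$. \eop

\end{document}
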